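\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}{Definition}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\one}{\mathbf 1}
\newcommand{\Fol}{\operatorname{Fol}}
\newcommand{\dens}{\operatorname{dens}}
\newcommand{\diam}{\operatorname{diam}}

\begin{document}
\title{The groups integrably orbit equivalent to a free group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine which finitely generated groups embed integrably into a free group, and which are integrably measure equivalent or integrably orbit equivalent to a nonabelian free group. Such a group is automatically accessible. It need not be virtually free: its one-ended factors are constrained only by the condition $\sum_n n^{-2}\log\Fol(n)<\infty$ on their F{\o}lner functions. In particular $\Z^2*\Z$ is integrably orbit equivalent to $\F_2$, contrary to a theorem of Bowen. Rigidity does hold if the cocycle defined on the free group is bounded. We also show that accessibility is an invariant of integrable measure equivalence.
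\end{abstract}

\tableofcontents

\section{Introduction}

Measure equivalence (ME) \cite{Gro93} retains little of the geometry of a group. More is retained if the cocycles are required to be integrable, which leads to {\bf integrable measure equivalence} (IME) and {\bf integrable orbit equivalence} (IOE). Rigidity theorems for IME are known for real hyperbolic lattices \cite{BFS13}, for groups of polynomial growth \cite{Aus16} and for right-angled Artin groups with finite outer automorphism group \cite{HH23}.

The ME class of a nonabelian free group is very large \cite{Gab05}. The main theorem of Bowen's paper \cite{Bow17} asserts that a finitely generated accessible group with a strict integrable embedding into a free group is virtually free, and hence that the same holds for accessible groups IOE to a free group. Bowen asks whether accessibility is needed, whether strictness is needed, and whether IOE can be replaced by IME.

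We give a complete classification in each of these settings. Accessibility turns out to be automatic and strictness to be irrelevant. However, the conclusion of Bowen's theorem is false, both for embeddings and for IOE, and has to be replaced by an isoperimetric condition. We begin with the definitions.

\subsection{Accessible groups and F{\o}lner functions}

A finitely generated group is {\bf accessible} if it has a {\bf terminal splitting}: a decomposition as a finite graph of groups with finite edge groups in which each vertex group is finite or one-ended. Finitely presented groups are accessible \cite{Dun85}, but some finitely generated groups are not \cite{Dun93}. The one-ended vertex groups are finitely generated and undistorted, and up to conjugacy they do not depend on the terminal splitting. We call them the {\bf one-ended factors}.

The {\bf F{\o}lner function} $\Fol_H(t)$ of a finitely generated group $H$ is the least size of a nonempty finite set $A\subset H$ whose edge boundary in a fixed Cayley graph satisfies $|\partial A|\le |A|/t$. It is $\infty$ if there is no such set.

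\begin{defn}
A finitely generated group is {\bf admissible} if it is accessible and each of its one-ended factors $H$ satisfies
\begin{equation}\label{eq:F}
\sum_{n\ge1}\frac{\log \Fol_H(n)}{n^2}<\infty. \tag{$*$}
\end{equation}
\end{defn}

Condition \eqref{eq:F} does not depend on the generating set. It implies subexponential growth, by the Coulhon--Saloff-Coste inequality \cite{CS93}. It holds for virtually nilpotent groups. More generally it holds if the growth is at most $\exp(Cn^a)$ with $a<1/2$, since suitable balls then give $\log\Fol_H(t)=O(t^{a/(1-a)})$.

\subsection{Integrable embeddings and couplings}

Let $\Gamma,G$ be finitely generated and let $\Gamma$ act on a probability space $(X,\mu)$ preserving the measure. A measurable map $\alpha:\Gamma\times X\to G$ is a {\bf cocycle} if $\alpha(gg',x)=\alpha(g,g'x)\alpha(g',x)$. It is $L^p$ if the word length $|\alpha(g,\cdot)|$ lies in $L^p(X)$ for each $g$, and {\bf integrable} if it is $L^1$. An integrable cocycle is an {\bf integrable embedding} if $\{g:\alpha(g,x)=1\}$ is finite for a.e.\ $x$. The embedding is {\bf strict} if the maps $g\mapsto\alpha(g,x)$ have fibers of uniformly bounded size. (The definition of an integrable embedding in \cite[Appendix B]{Aus16} asks for bounded fibers on sets of measure close to $1$. By mass transport this is the same notion.)

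An {\bf ME coupling} is a standard measure space $\Omega$ with commuting free measure-preserving actions of $\Gamma$ and $G$, together with finite-measure fundamental domains $X$ for $G$ and $X'$ for $\Gamma$. Its cocycles $\alpha:\Gamma\times X\to G$ and $\beta:G\times X'\to\Gamma$ are defined by $(g,\alpha(g,x))x\in X$ and $(\beta(t,x'),t)x'\in X'$. The groups are $L^p$-ME if there is a coupling with both cocycles $L^p$. They are $L^p$-OE if they have free ergodic probability-measure-preserving actions with the same orbits and $L^p$ orbit cocycles; this gives such a coupling with $X=X'$. For $p=1$ these notions are IME and IOE.

\subsection{A counterexample}

Let $\Z^2$ act by translation on the square $X$ of the group of $2$-adic integers. Write $x\in X$ as a sequence of digits $x_1,x_2,\ldots\in\{0,1\}^2$. Let $\F_4$ have basis $\{a_c:c\in\{0,1\}^2\}$, and put
$$w_n(x)=a_{x_n}\cdots a_{x_1},\qquad \alpha(g,x)=w_n(gx)^{-1}w_n(x)\quad\text{for large }n.$$
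For a.e.\ $x$, the points $x$ and $gx$ differ in finitely many digits, so $\alpha$ is well defined. It is clearly a cocycle. If $\alpha(g,x)=\alpha(g',x)$ then $w_n(gx)=w_n(g'x)$ for all large $n$, so $g=g'$. A standard generator $s$ changes exactly the first $n$ digits with probability $2^{-n}$, and then $|\alpha(s,x)|\le 2n$. Thus $\alpha$ is a strict integrable embedding of $\Z^2$ into $\F_4$, contradicting \cite[Theorem 1.1]{Bow17}.

The error is in Claim 1 of the proof of \cite[Proposition 3.5]{Bow17} (we use the numbering of the arXiv version). There a mass transport estimate, proved for a fixed element of the free group, is applied to an element $r_n(x)$ that depends on $x$. In the example above, the sets $F(n,x)$ of that proof are $2^n\times2^n$ squares, and their boundaries are not bounded. The theorem on end compactifications in \cite{Bow17} does not use this step.

\subsection{Results}

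\begin{thm}\label{thm:main}
Let $\Gamma$ be any finitely generated group and let $r\ge2$.
\begin{enumerate}
\item $\Gamma$ has an integrable embedding into a finitely generated free group if and only if it is admissible. In that case it has a strict one.
\item $\Gamma$ is IME to $\F_r$ if and only if it is admissible and has infinitely many ends.
\item $\Gamma$ is IOE to $\F_r$ if and only if it is admissible and $\beta_1^{(2)}(\Gamma)=r-1$.
\end{enumerate}
\end{thm}

For an infinite admissible group, the first $\ell^2$-Betti number is read off from a terminal splitting as $\sum_e1/|\Gamma_e|-\sum_v1/|\Gamma_v|$, with $1/\infty=0$. So $H*\Z$ is IOE to $\F_2$ for every infinite finitely generated nilpotent group $H$.

On the other hand, a finite graph of finite groups is virtually free \cite{KPS73}. So Bowen's conclusion is valid, with neither accessibility nor strictness assumed, for groups with no one-ended subgroup of subexponential growth. For a linear group, admissibility means that the group is accessible with virtually nilpotent one-ended factors, by the Tits alternative and the Milnor--Wolf theorem.

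The next result shows that free groups are $L^p$-rigid exactly when $p=\infty$.

\begin{thm}\label{thm:p}
\begin{enumerate}
\item If $1\le p<d$, then $\Z^d*\Z$ is $L^p$-OE to $\F_2$.
\item Let $\Gamma$ be finitely generated. Suppose there is an ME coupling of $\Gamma$ with a finitely generated free group $G$ in which $\alpha:\Gamma\times X\to G$ is integrable and $\beta:G\times X'\to\Gamma$ is $L^\infty$. Then $\Gamma$ is virtually free.
\end{enumerate}
\end{thm}

The closest earlier result to part 2 is \cite[Theorem 2]{DKLT24}. It applies to any hyperbolic $G$ and shows that $\Gamma$ is hyperbolic, provided that the coupling is cobounded and $\alpha$ is $L^{1+\epsilon}$. The same paper asks whether hyperbolicity is an invariant of $L^\infty$-ME. Part 2 answers this when the hyperbolic group is free, and part 1 shows that hyperbolicity is not an invariant of $L^p$-OE for any finite $p$.

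Our method also gives a measured counterpart of the quasi-isometry invariance of accessibility \cite{TW93}.

\begin{thm}\label{thm:acc}
A finitely generated group that is IME to an accessible group is accessible.
\end{thm}

The ``flights'' of Section \ref{sec:prelim} come from \cite{Bow17}. The use of von Neumann dimension to bound splittings goes back to Linnell \cite{Lin83}, who assumed a bound on the orders of the finite subgroups. In Section \ref{sec:acc} integrability takes the place of that bound. The example above and Section \ref{sec:hier} are in the spirit of the F{\o}lner tiling couplings of \cite{DKLT22}. The passage from ME to orbit equivalence rests on the matching method of Lyons and Nazarov \cite{LN11}.

We leave open whether \eqref{eq:F} forces a group to be virtually nilpotent. A positive answer would prove Grigorchuk's gap conjecture \cite{Gri14} for every exponent below $1/2$.

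\section{Preliminaries}\label{sec:prelim}

Each group $\Gamma$ comes with a finite generating set $S$, which is a basis if the group is free. The Cayley graph has an edge $(g,s)$ from $g$ to $gs$ for each $(g,s)\in\Gamma\times S$, so $\Gamma$ acts freely on edges. The word metric is $d_\Gamma$. A {\bf cut} is a set $A\subset\Gamma$ with $\partial A$ finite; there are countably many cuts. For $u:\Gamma\to\mathbb R$ put $\nabla u(g,s)=u(gs)-u(g)$. The notation $\lesssim$ hides deterministic constants that depend only on the fixed data.

\subsection{Mass transport and dimension}

After taking a product with a Bernoulli shift, we may assume that $\Gamma$ acts freely on $X$. A {\bf random $\Gamma$-set} is a measurable family $I=(I_x)_{x\in X}$ of countable sets, with compatible bijections $g:I_x\to I_{gx}$, that admits a measurable equivariant map $\lambda:I\to\Gamma$. For an invariant function $u\ge0$ on $I$ put
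$$\int_Iu=\E\sum_{i\in\lambda^{-1}(1)}u(i),\qquad \dens(I)=\int_I1 .$$
These quantities do not depend on $\lambda$. For invariant $m\ge0$ we have the {\bf mass transport principle}
$$\int_{i\in I}\sum_{j\in J}m(i,j)=\int_{j\in J}\sum_{i\in I}m(i,j).$$
Because the action is free, a choice among finitely many equivariantly defined options can always be made equivariantly. In particular, a deterministic orbit $\Gamma/K$ with $K$ finite is a random $\Gamma$-set, of density $1/|K|$.

An equivariant measurable field of closed subspaces $W\subset\ell^2(I)$ has von Neumann dimension $\dim W=\int_{i\in I}\langle P_W\delta_i,\delta_i\rangle$, where $P_W$ is the orthogonal projection. We use the following standard facts \cite{Gab02,Luc02}.
\begin{itemize}
\item Dimension is monotone and subadditive. If $W\subset W'$ have the same finite dimension, then $W=W'$ almost surely.
\item The rank--nullity formula holds for bounded equivariant operators.
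\item If $W$ is the closed span of an equivariant family of vectors indexed by $J$, then $\dim W\le\dens(J)$. The same bound holds if an equivariant family of continuous functionals indexed by $J$ separates the points of $W$.
\end{itemize}

\subsection{Flights}

Let $\alpha:\Gamma\times X\to G$ be an integrable embedding, and define $f=f_x:\Gamma\to G$ by $f_x(g)=\alpha(g^{-1},x)^{-1}$. The cocycle identity gives
$$f_{\gamma x}(\gamma g)=\alpha(\gamma,x)f_x(g),\qquad f_x(g)^{-1}f_x(gs)=\alpha(s^{-1},g^{-1}x)^{-1}.$$
So $f$ is equivariant when $\Gamma$ acts on $G$ through $\alpha$, and it has finite fibers almost surely. Choose geodesics in $G$ left-invariantly. The {\bf flight} of the edge $(g,s)$ is the geodesic from $f(g)$ to $f(gs)$.

\begin{lem}\label{lem:flight}
Let $U$ be the set of edges of the Cayley graph of $G$ that lie on some flight, and let $c(e)$ be the number of flights through $e$. Then
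$$M:=\int_Uc=\sum_{s\in S}\E|\alpha(s^{-1},\cdot)|<\infty .$$
Almost surely, the preimage under $f$ of every cut is a cut.
\end{lem}

\begin{proof}
$U$ is a random $\Gamma$-set: map $e$ to one of the finitely many $g$ for which $f(g)$ is nearest to $e$. The formula is the mass transport principle. It follows that $c$ is finite everywhere, almost surely. The flight of each edge of $\partial f^{-1}(B)$ crosses $\partial B$, which gives the last assertion.
\end{proof}

If $G$ is free, then $U$ is the edge set of the subtree spanned by $f(\Gamma)$, which we call the {\bf hull}. The two sides of $e\in U$ pull back to complementary nonempty cuts with exactly $c(e)$ boundary edges.

Now suppose that $\alpha$ is integrable and comes from an ME coupling. Then $\alpha$ is an integrable embedding, because $X$ has finite measure and so meets almost every $\Gamma$-orbit in $\Omega$ in a finite set. Define $\check f=\check f_x:G\to\Gamma$ by $(\check f_x(t),t)^{-1}x\in X'$. This map is equivariant, and it is a left translate of the map associated with $\beta$ at the point $\Gamma x\cap X'$. So $\check f$ is Lipschitz with a deterministic constant if $\beta$ is $L^\infty$, and it pulls cuts back to cuts if $\beta$ is integrable. By equivariance,
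\begin{equation}\label{eq:disp}
\text{the law of } d_\Gamma(g,\check ff(g)) \text{ does not depend on } g .
\end{equation}

\subsection{Isoperimetry}

A one-ended group $H$ is not virtually cyclic, so its growth is at least quadratic. By \cite{CS93}, its balls and its finite subsets therefore satisfy
\begin{equation}\label{eq:quad}
|B(1,R)|\gtrsim R^2,\qquad |\partial A|\gtrsim|A|^{1/2}.
\end{equation}
Let $\Lambda(v)=\min\{|\partial A|/|A|:1\le|A|\le v\}$. Since $\Lambda(v)>1/t$ exactly when $\Fol_H(t)>v$, for any $K>1$ we have
$$\sum_{n\ge0}\Lambda(K^n)=\int_0^\infty\lceil\log_K\Fol_H(t)\rceil\,\frac{dt}{t^2}.$$
The function $\Fol_H$ is nondecreasing and equals $1$ near $0$. Hence
\begin{equation}\label{eq:equiv}
\eqref{eq:F}\iff\sum_n\Lambda(K^n)<\infty\iff\sum_k2^{-k}\log\Fol_H(2^k)<\infty .
\end{equation}

\section{Accessibility}\label{sec:acc}

In this section $\Gamma$ is infinite. We prove the following criterion and apply it twice.

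\begin{prop}\label{prop:crit}
Let $(A_j)_{j\in J}$ be an equivariant random family of cuts of $\Gamma$ with $\int_J|\partial A_j|<\infty$. Suppose that, almost surely, the closed span $W$ of the vectors $\nabla\one_{A_j}$ in $\ell^2(\Gamma\times S)$ contains $\nabla\one_A$ for every cut $A$. Then $\Gamma$ is accessible.
\end{prop}

We need the structure trees of Dicks and Dunwoody \cite[Theorem II.2.20]{DD89}; see also \cite{TW93}. We subdivide them to remove inversions.

\begin{thm}\label{thm:DD}
There are trees $T_1,T_2,\ldots$, on which $\Gamma$ acts cocompactly without inversions, and equivariant maps $p_n$ from $\Gamma$ to the vertices of $T_n$, with the following properties.
\begin{itemize}
\item The preimage of either side of an edge of $T_n$ is a nonempty cut with at most $n$ boundary edges.
\item Every cut with at most $n$ boundary edges is a finite Boolean combination of these preimages.
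\item $T_{n-1}$ is obtained from $T_n$ by collapsing an invariant set of edges.
\end{itemize}
\end{thm}

An edge stabilizer of $T_n$ acts freely on the boundary of the corresponding cut, so it has order at most $n$. Also, the indicator of a finite Boolean combination of half-trees is a constant plus a finite linear combination of indicators of half-trees.

A {\bf leaf tree} is an equivariant random tree $\cT$ whose leaves are the elements of $\Gamma$, whose edge set $E(\cT)$ has finite density, and in which every edge $e$ divides $\Gamma$ into two nonempty cuts. Choose one of them, $A_e$, equivariantly. Let $W(\cT)$ be the closed span of the vectors $\nabla\one_{A_e}$, and let $N$ be the set of vertices of finite degree that are not leaves.

\begin{lem}\label{lem:dim}
Let $\cT$ be a leaf tree that is either (i) locally finite, or (ii) deterministic with finitely many orbits of edges. Then
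$$\dim W(\cT)=\dens E(\cT)-\dens N .$$
In case (i), $W(\cT)$ contains every $\nabla u$ that lies in $\ell^2(\Gamma\times S)$.
\end{lem}

\begin{proof}
For $v\in N$, let $e(v)$ be the first edge of a shortest path from $v$ to a leaf. These edges are distinct, so the set $E'$ of remaining edges has density $\dens E(\cT)-\dens N$. Let each $v\in N$ follow the chosen edges until it leaves $N$, and send unit mass to the last edge used. Every edge receives finite mass, so only finitely many vertices flow through any given $v\in N$.

The branches at $v\in N$ partition $\Gamma$. So the vectors $\nabla\one_{A_e}$ for the edges $e$ at $v$ sum to zero when given suitable signs. By induction on the number of vertices flowing through $v$, the vector $\nabla\one_{A_{e(v)}}$ is a linear combination of vectors indexed by $E'$. Hence $\dim W(\cT)\le\dens E'$.

For the reverse inequality, let $l_e$ be the largest $\cT$-distance between the endpoints of an edge of $\partial A_e$, and put $w_e=1/(l_e|\partial A_e|)$. Define
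$$\Psi:\ell^2(E(\cT))\to\ell^2(\Gamma\times S),\qquad \Psi\delta_e=w_e\nabla\one_{A_e}.$$
The absolute row and column sums of $\Psi$ are at most $1$, so $\Psi$ is bounded. Its range is dense in $W(\cT)$. Given $a\in\ker\Psi$, let $u$ be a function on the vertices of $\cT$ that increases by $w_ea(e)$ across $e$ in the direction of $A_e$. Then $\nabla(u|_\Gamma)=\Psi a=0$, so we may normalize $u$ to vanish on $\Gamma$.

In case (ii), a vertex of infinite degree is joined to leaves by infinitely many edge-disjoint paths of bounded length. The increments of $u$ are square-summable, so $u$ vanishes at such a vertex. In both cases, therefore, the continuous functionals $a\mapsto u(v)$ for $v\in N$ separate the points of $\ker\Psi$. So $\dim\ker\Psi\le\dens N$, and rank--nullity gives $\dim W(\cT)\ge\dens E'$.

In case (i), contracting the chosen edges produces a tree with vertex set $\Gamma$ and edge set $E'$. Let $Z$ be the closed subspace of $\ell^2(\Gamma\times S)$ consisting of gradients. The functionals $\nabla u\mapsto u(g)-u(g')$, for the edges $gg'$ of the contracted tree, separate the points of $Z$. So $\dim Z\le\dens E'=\dim W(\cT)$. Since $W(\cT)\subset Z$, the two spaces are equal.
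\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:crit}]
For a cocompact action without inversions on a tree $T$, with finite edge stabilizers, put
$$b(T)=\sum_e\frac1{|\Gamma_e|}-\sum_v\frac1{|\Gamma_v|},$$
where the sums are over orbits of edges and vertices. Form a leaf tree $T_n^+$ by attaching each $g\in\Gamma$ as a new leaf at $p_n(g)$. A vertex of $T_n$ has finite degree in $T_n^+$ exactly when its stabilizer is finite. So Lemma \ref{lem:dim} gives $\dim W(T_n^+)=1+b(T_n)$.

By hypothesis $W(T_n^+)\subset W$. By Theorem \ref{thm:DD}, $\nabla\one_{A_j}\in W(T_{n-1}^+)$ whenever $|\partial A_j|<n$. Therefore
\begin{equation}\label{eq:incr}
b(T_n)-b(T_{n-1})\le\dens\{j:|\partial A_j|\ge n\}=o(1/n),
\end{equation}
where the last step uses $\int_J|\partial A_j|<\infty$. Call $n$ {\bf active} if some vertex stabilizer of $T_{n-1}$ is not virtually cyclic and fixes no vertex of $T_n$. Here finite groups count as virtually cyclic.

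\medskip\noindent{\bf Claim 1}. If $n$ is active then $b(T_n)-b(T_{n-1})\ge1/(6n)$.

\begin{proof}[Proof of Claim 1]
For a vertex $v$ of $T_{n-1}$, let $T_v\subset T_n$ be the subtree that collapses to $v$, with its $\Gamma_v$-action. The difference in the claim is the sum, over orbits of $v$, of the terms $b(T_v)+1/|\Gamma_v|$.

In the graph of groups $\Gamma_v\backslash T_v$, repeatedly contract any non-loop edge whose group equals one of the adjacent vertex groups. This does not change $b(T_v)$. If no edge remains, then $\Gamma_v$ fixes a vertex of $T_v$ and the term is $0$. Otherwise $\Gamma_v$ is infinite and the term is $b(T_v)$. Build the remaining graph one edge at a time, keeping it connected.

The first edge, with its endpoints, contributes $1/|K|-1/|K'|$ if it is a loop, and $1/|K|-1/|K'|-1/|K''|$ if not. Here $K$ is the edge group, $K',K''$ are the vertex groups, and in the second case both indices are at least $2$. This contribution is at least $1/(6n)$, except that it is $0$ for a loop with $K=K'$ and for a segment with both indices $2$. Each further edge, together with its new endpoint if it has one, contributes at least $1/(2n)$. The two exceptional one-edge graphs have virtually cyclic fundamental group. So all terms are nonnegative, and if $n$ is active then one of them is at least $1/(6n)$.
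\end{proof}

By \eqref{eq:incr} and Claim 1, there is $n_0$ such that no $n>n_0$ is active.

\medskip\noindent{\bf Claim 2}. A vertex stabilizer $H$ of $T_{n_0}$ that is not virtually cyclic is one-ended.

\begin{proof}[Proof of Claim 2]
$H$ is finitely generated, since $\Gamma$ is and the edge groups are finite. By induction, $H$ fixes a vertex $v_n$ of $T_n$ for every $n\ge n_0$. As edge stabilizers are finite, a given edge of $T_n$ lies on $[v_n,p_n(h)]=h[v_n,p_n(1)]$ for only finitely many $h\in H$. So the preimage of each half-tree meets $H$ in a finite or cofinite subset of $H$. By Theorem \ref{thm:DD}, the same is true of every cut of $\Gamma$.

Suppose that $H$ has more than one end. By Stallings' theorem \cite{DD89}, it splits nontrivially over a finite group. Use this splitting to refine $T_{n_0}$ to a $\Gamma$-tree with finite edge stabilizers on which some $h\in H$ is hyperbolic. Take an edge on the axis of $h$. The preimage of one of its sides under an orbit map is a cut of $\Gamma$. This cut contains $h^m$ for all large $m$ and omits $h^{-m}$ for all large $m$, a contradiction.
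\end{proof}

Infinite virtually cyclic groups split as finite graphs of finite groups. So $T_{n_0}$ can be refined to a terminal splitting.
\end{proof}

\begin{prop}\label{prop:acc}
If $\Gamma$ has an integrable embedding into a finitely generated free group, then $\Gamma$ is accessible.
\end{prop}

\begin{proof}
Attach each $g\in\Gamma$ to the hull as a new leaf at $f(g)$. By Lemma \ref{lem:flight}, the result is a locally finite leaf tree with $\int_e|\partial A_e|<\infty$. By Lemma \ref{lem:dim}, its cuts satisfy the hypothesis of Proposition \ref{prop:crit}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:acc}]
Let $\Gamma$ be IME to an accessible group $G$. Accessibility implies that, for some $n$, the cuts $B_e\subset G$ given by the edges of the $n$-th structure tree of $G$ generate all cuts of $G$ (\cite[IV.7.6]{DD89}, \cite{TW93}). Consider the family consisting of the singletons of $\Gamma$ and those sets $f^{-1}(B_e)$ that have nonempty boundary. Each edge of the Cayley graph of $G$ lies in boundedly many of the sets $\partial B_e$. So a Cayley edge of $\Gamma$ whose flight has length $l$ lies in $\lesssim l+1$ boundaries from the family. By mass transport, the family satisfies the integrability hypothesis of Proposition \ref{prop:crit}.

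Let $A$ be a cut of $\Gamma$. Then $\check f^{-1}(A)$ is a cut of $G$. So $A'=(\check ff)^{-1}(A)$ is a cut, and $\nabla\one_{A'}$ lies in the span of the family. It remains to show that the cut $A\triangle A'$ is finite.

Fix an infinite set $D\subset\Gamma$. By \eqref{eq:disp} and Fatou's lemma, the probability that $d_\Gamma(g,\check ff(g))\le R$ for infinitely many $g\in D$ tends to $1$ as $R\to\infty$. So almost surely, for each of the countably many infinite cuts $D$, this happens for some $R$. But if $g\in A\triangle A'$ and $d_\Gamma(g,\check ff(g))\le R$, then $g$ is within distance $R$ of $\partial A$, and there are only finitely many such $g$. So $A\triangle A'$ is finite.
\end{proof}

\section{One-ended subgroups}

\begin{prop}\label{prop:one}
Let $H$ be a one-ended group with an integrable embedding into a finitely generated free group $G$. Then $H$ satisfies \eqref{eq:F}, and
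$$\E\,d_G(f(1),f(h))=o(|h|)\qquad\text{as } |h|\to\infty \text{ in } H.$$
\end{prop}

\begin{proof}
Every cut of $H$ is finite or cofinite. So for each edge $e$ of the hull, exactly one side has finite preimage. Call this preimage $A_e$, and orient $e$ away from that side. Lemma \ref{lem:flight} gives $\int_U|\partial A_e|=M<\infty$.

The fibers of $f$ are finite and $H$ is infinite, so each vertex of the hull has an outgoing edge. It has only one, since two cofinite sets cannot be disjoint. Following outgoing edges from $f(g)$ gives a ray $e_1(g),e_2(g),\ldots$ with $g\in A_{e_n(g)}$ for all $n$. Write $A_n=A_{e_n(1)}$. Let each edge $e$ send mass $|\partial A_e|/|A_e|$ to every element of $A_e$. Then
\begin{equation}\label{eq:sum}
M\ge\sum_{n\ge1}\E\,\Lambda(|A_n|).
\end{equation}

Choose $C$ so that the fiber of $f$ through $1$ has at most $C$ elements with probability at least $3/4$. Let $D$ be the degree of the Cayley tree of $G$. A given edge is $e_n(g)$ for at most $CD^n$ elements $g$ whose fiber has size at most $C$. By mass transport and \eqref{eq:quad},
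$$\mathbb P\big(|f^{-1}f(1)|\le C,\ |A_n|>K^n\big)\le CD^n\dens\{e:|A_e|>K^n\}\lesssim CD^nMK^{-n/2}.$$
If $K$ is large, this probability is at most $1/4$ for all $n\ge1$. Then $|A_n|\le K^n$ with probability at least $1/2$, and \eqref{eq:sum} gives $\sum_{n\ge1}\Lambda(K^n)\le2M$. By \eqref{eq:equiv}, this proves \eqref{eq:F}.

The distance $d_G(f(1),f(h))$ is the number of edges $e$ such that $A_e$ contains exactly one of $1,h$. Fix $L$. By mass transport, the edges with $|A_e|\le L$ contribute at most $2L\dens(U)\le 2LM$ in expectation. By the triangle inequality and invariance, the other edges contribute at most $\eta_L|h|$, where $\eta_L=\int_U|\partial A_e|\,\one_{|A_e|>L}$. Since $\eta_L\to0$ as $L\to\infty$, the second assertion follows.
\end{proof}

\section{Hierarchies}\label{sec:hier}

\begin{defn}
A {\bf hierarchy} on a countably infinite set is a family $\cH$ of nonempty finite subsets such that
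\begin{itemize}
\item any two members are nested or disjoint;
\item every singleton is a member, and every finite subset lies in a member;
\item every member that is not a singleton is the disjoint union of two members, its {\bf children}.
\end{itemize}
Joining each member to its children gives a tree. The distance $\rho(a,a')$ between the leaves $\{a\}$ and $\{a'\}$ is the number of members containing exactly one of $a,a'$. An {\bf $L^p$ hierarchy} on a finitely generated group $H$ is an $H$-invariant random hierarchy with
$$\E\,\rho(1,s)^p<\infty\quad(s\in S),\qquad \int_{A\in\cH}\diam(A)^p<\infty .$$
\end{defn}

\begin{lem}\label{lem:Zd}
$\Z^d$ has an $L^p$ hierarchy whenever $1\le p<d$.
\end{lem}

\begin{proof}
Start from the partition into singletons, and repeatedly double the boxes of the partition, running through the coordinate directions cyclically. Translate the resulting sequence of partitions by a uniformly random vector of $2$-adic integers. The boxes of the $n$-th partition have density $2^{-n}$ and diameter $\lesssim2^{n/d}$. They separate two given neighbors with probability $\lesssim2^{-n/d}$. Both conditions follow.
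\end{proof}

\begin{prop}\label{prop:hier}
Every one-ended group $H$ satisfying \eqref{eq:F} has an $L^1$ hierarchy.
\end{prop}

\begin{proof}
Put $v_k=\Fol_H(2^k)$. By \eqref{eq:equiv}, $\sum_k2^{-k}\log v_k<\infty$. In particular $\log v_k\lesssim2^k$.

\medskip\noindent{\bf Claim 1}. There is an invariant random sequence $Q_0,Q_1,\ldots$ of partitions of $H$ into connected sets, each refining the next, with the following properties. $Q_0$ consists of singletons. The classes of $Q_k$ have size at most $v_k$ and diameter $\lesssim4^k$. A given edge joins different classes of $Q_k$ with probability $\lesssim2^{-k}$.

\begin{proof}[Proof of Claim 1]
We combine two standard devices, ball growing and random priorities. Fix $k\ge1$, put $\epsilon=2^{-k}$, and take $\Phi$ with $|\Phi|=v_k$ and $|\partial\Phi|\le\epsilon|\Phi|$. Exhaust $\Phi$ by successively removing balls of the graph induced on the remaining set. Each time, use the least radius for which at most $\epsilon$ times the size of the ball is the number of edges from the ball to the rest of the remaining set. While this condition fails, increasing the radius by $1$ multiplies the size of the ball by at least $1+\epsilon/(2|S|)$. So all radii are $\lesssim\epsilon^{-1}\log v_k\lesssim4^k$. The boundaries of the pieces have total size at most $3\epsilon|\Phi|$. Hence some piece $\Phi_k$ has $|\partial\Phi_k|\le3\epsilon|\Phi_k|$.

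Give the elements of $H$ independent uniform labels in $[0,1]$. Map $g$ to the element of $g\Phi_k^{-1}$ with least label, and let $P_k$ be the partition into fibers of this map. Each class lies in a left translate of $\Phi_k$. The probability that $P_k$ separates $g$ from $gs$ is
$$\frac{|g\Phi_k^{-1}\triangle gs\Phi_k^{-1}|}{|g\Phi_k^{-1}\cup gs\Phi_k^{-1}|}\le\frac{|\partial\Phi_k|}{|\Phi_k|}\le3\cdot2^{-k}.$$
For $k\ge1$, delete every edge whose endpoints are separated by some $P_j$ with $j\ge k$, and let $Q_k$ be the partition into components.
\end{proof}

\noindent{\bf Claim 2}. Let $A\subset H$ be finite and connected, and let $R\ge1$ be an integer. Then $\diam(A)\lesssim R|\partial A|+|A|/R$. Moreover, any $m$ points of $A$ can be ordered as $x_1,\ldots,x_m$ so that
$$\sum_{i<m}d_H(x_i,x_{i+1})\lesssim R|\partial A|+|A|/R+Rm .$$

\begin{proof}[Proof of Claim 2]
Let $N\subset A$ be a maximal set with pairwise distances greater than $2R$. The $R$-balls around the points of $N$ are disjoint, and each either lies in $A$ or contains an edge of $\partial A$. By \eqref{eq:quad}, $|N|\lesssim|\partial A|+|A|/R^2$. Every point of $A$ is within $2R$ of $N$, and $A$ is connected. So $N$ and the $m$ given points are the vertices of a tree whose edges have length at most $4R+1$. The first assertion follows by taking any two points, and the second by walking around the tree.
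\end{proof}

We now interpolate between $Q_k$ and $Q_{k+1}$. Let $A\in Q_{k+1}$ be the union of $m$ classes of $Q_k$. Choose a point in each class, and order the classes as $B_1,\ldots,B_m$ using Claim 2 with $R=\lceil2^{k/2}\rceil$. Let $x_i\in B_i$ be the chosen points. Both $m$ and $|\partial A|$ are at most $\sum_i|\partial B_i|$, so
$$L(A):=\sum_i\diam(B_i)+\sum_{i<m}d_H(x_i,x_{i+1})\lesssim R\sum_i|\partial B_i|+|A|/R .$$
We have $\int_{B\in Q_k}|\partial B|\lesssim2^{-k}$ and $\int_{A\in Q_{k+1}}|A|=1$. Hence
\begin{equation}\label{eq:L}
\int_{A\in Q_{k+1}}L(A)\lesssim2^{-k/2},\qquad\int_{A\in Q_{k+1}}m\lesssim2^{-k}.
\end{equation}

Merge $B_1,\ldots,B_m$ in rounds. In each round, pair off consecutive sets, leaving over at most the last one. After at most $1+\log_2v_{k+1}$ rounds only $A$ remains. Let $\cH$ consist of the singletons and all sets created in this way, over all $k$ and $A$. By Claim 1, every finite subset of $H$ almost surely lies in a class of some $Q_k$. So $\cH$ is a hierarchy, and it is invariant if the choices are made equivariantly.

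A set created at stage $k$ can separate $1$ from $s$ only if $Q_k$ does. Thus
$$\E\,\rho(1,s)\lesssim1+\sum_k2^{-k}(1+\log v_{k+1})<\infty .$$
The sets created inside $A$ in a single round are disjoint unions of consecutive $B_i$, so their diameters sum to at most $L(A)$. In round $i$ at most $2^{1-i}m$ sets are created, each of diameter $\lesssim4^k$. Use the first bound for $i\le2k$ and the second for $i>2k$. The diameters of all sets created inside $A$ then sum to $\lesssim kL(A)+m$. By \eqref{eq:L},
$$\int_{A\in\cH}\diam(A)\lesssim\sum_k(k+1)2^{-k/2}<\infty .\qedhere$$
\end{proof}

\section{Constructing couplings}

\begin{prop}\label{prop:build}
Let $1\le p<\infty$ and $r\ge2$. Let $\Gamma$ be an accessible group with infinitely many ends whose one-ended factors are amenable and have $L^p$ hierarchies. Then there is an $L^p$-ME coupling of $\Gamma$ with $\F_r$ whose cocycle into $\F_r$ is a strict integrable embedding. If $\beta_1^{(2)}(\Gamma)=r-1$, then $\Gamma$ is $L^p$-OE to $\F_r$.
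\end{prop}

We first turn the Bass--Serre tree into a random $3$-regular tree, and then put a free group action on a subset of its vertices. For the last assertion we use the following result of Grabowski, M\'ath\'e and Pikhurko \cite[Theorem 1.6]{GMP22}, which builds on \cite{LN11}.

\begin{thm}\label{thm:GMP}
Let a group $\Delta$ act by measure-preserving Borel automorphisms on a standard atomless finite measure space, and let $A,B$ be sets of measure $1$. Suppose that, up to null sets, each of $A,B$ is covered by finitely many translates of the other. Suppose also that for each $\eta>0$ there is a finite set $R\subset\Delta$ with
$$\mu(RU\cap A)\ge\min\{1-\eta,\ \mu(U)/\eta\}\quad\text{for all measurable }U\subset A.$$
Then, after discarding null sets, $A$ and $B$ are equidecomposable with finitely many Borel pieces.
\end{thm}

\subsection{A random trivalent tree}

Let $\Gamma$ be as in Proposition \ref{prop:build}. Take the minimal subtree of the Bass--Serre tree of a terminal splitting. It has no leaves and is neither a point nor a line. Suppress its vertices of degree two, and call the result $\cS$. All degrees in $\cS$ are at least $3$. The action, now possibly with inversions, is cocompact and has finite edge stabilizers. The vertices of infinite degree are those whose stabilizers are one-ended factors. Let $E$ be the edge set of $\cS$, with orbit representatives $e_1,\ldots,e_q$, and let $E_v$ be the set of edges at $v$.

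For one vertex $v$ in each orbit, we define a $\Gamma_v$-invariant random trivalent tree whose free half-edges are indexed by $E_v$. If $E_v$ is finite, we choose such a finite tree uniformly at random.

Suppose that $E_v$ is infinite. Put $H=\Gamma_v$ and let $\cH$ be an $L^p$ hierarchy on $H$. Fix representatives $c_i$ for the finitely many $H$-orbits in $E_v$. For $e\in Hc_i$, choose $j(e)$ independently and uniformly from the finite set $\{h\in H:hc_i=e\}$. The map $j:E_v\to H$ has bounded fibers. Take the nonempty sets $j^{-1}(A)$ for $A\in\cH$, together with a uniformly random binary subdivision of each fiber of $j$. These form a hierarchy on $E_v$. Order the two children of each non-singleton member by an independent fair coin. The vertices of our tree are the non-singleton members. Each is joined to its children, where a child $\{e\}$ stands for the half-edge $e$.

Transport these laws to all vertices of $\cS$, sample independently at different vertices, and glue the half-edges according to $\cS$. The result is a $3$-regular tree $T$ whose edge set contains $E$. The underlying probability space is $X=[0,1]^\Gamma\times\prod_vX_v$, where $X_v$ carries the randomness used at $v$. The first factor makes the action free.

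\begin{lem}\label{lem:tree}
There are equivariant maps $f:\Gamma\to V(T)$ and $\lambda:V(T)\to\Gamma$, with fibers of bounded size, that have the following property. Let $\cG$ be the bounded-degree graph on $\Gamma\sqcup V(T)$ formed by the Cayley graph, the tree $T$, and the edges $\{g,f(g)\}$ and $\{u,\lambda(u)\}$. Extend $f$ by the identity on $V(T)$, and $\lambda$ by the identity on $\Gamma$. If $\phi$ is an equivariant partial map on the vertices of $\cG$ with $d_\cG(a,\phi a)$ uniformly bounded, then
$$\int_ad_T(fa,f\phi a)^p<\infty,\qquad\int_ad_\Gamma(\lambda a,\lambda\phi a)^p<\infty .$$
\end{lem}

\begin{proof}
For $e\in\Gamma e_i$, choose equivariantly $\ell(e)\in\Gamma$ with $\ell(e)e_i=e$. The map $\ell$ is at most $q$-to-one. To each vertex $u$ of $T$ we assign a finite set $B_u\subset E$ and an element $\varepsilon(u)\in B_u$.
\begin{itemize}
\item If $u$ lies over a vertex $v$ of finite degree, put $B_u=E_v$ and choose $\varepsilon(u)$ equivariantly.
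\item Otherwise $u$ is a member of a hierarchy, and we put $B_u=u$. Descend from $u$ to its first child, and then always to the second child, until a singleton $\{\varepsilon(u)\}$ is reached.
\end{itemize}
Within one hierarchy the map $\varepsilon$ is injective. So $\lambda=\ell\circ\varepsilon$ has bounded fibers, and $V(T)$ has finite density. Let $f(g)$ be an equivariantly chosen endpoint in $T$ of the edge $ge_1$. Then $f$ has bounded fibers too. We need three estimates.

\medskip\noindent(a) {\em For fixed $e,e'\in E$, the distance $d_T(e,e')$ is in $L^p$.} By the triangle inequality we may assume that $e,e'\in E_v$ for some $v$. If $v$ has finite degree, the distance is bounded. Otherwise we may assume that $v$ is an orbit representative, and the distance is at most $\rho(j(e),j(e'))+O(1)$. The pair $(j(e),j(e'))$ takes finitely many values, so this is in $L^p$.

\medskip\noindent(b) {\em The function $\delta(u)=\diam\ell(B_u)$ satisfies $\int_u\delta(u)^p<\infty$.} It is bounded over vertices of finite degree. Let $v$ be a representative of infinite degree. The $\Gamma$-integral over vertices lying above $\Gamma v$ equals the $\Gamma_v$-integral over vertices lying above $v$. On $E_v$, the distance $d_\Gamma(\ell(e),j(e))$ is bounded. So $\delta(u)$ is bounded if $u$ lies in a fiber of $j$. Otherwise $u=j^{-1}(A)$ for a minimal $A\in\cH$, and $\delta(u)\lesssim\diam(A)$. Different $u$ give different $A$, so the estimate follows from the definition of an $L^p$ hierarchy.

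\medskip\noindent(c) {\em $\int_ud_T(u,\varepsilon(u))^p<\infty$.} In a hierarchy, each singleton has exactly one ancestor $n$ levels above it. Given the unordered hierarchy, the descent from that ancestor reaches the singleton with probability $2^{-n}$. By mass transport, the vertices whose descent has length $n$ have density $\lesssim2^{-n}$.

\medskip
We now check that $d_T(fa,fa')$ and $d_\Gamma(\lambda a,\lambda a')$ are $p$-integrable over the edges $aa'$ of $\cG$. For each of the four types of edge, one of these two distances is at most $1$. The other is estimated as follows.
\begin{itemize}
\item For a Cayley edge, $d_T(f(g),f(gs))\le d_T(ge_1,gse_1)+O(1)$. Apply (a).
\item For an edge $uu'$ of $T$, the sets $B_u$ and $B_{u'}$ intersect. So $d_\Gamma(\lambda u,\lambda u')\le\delta(u)+\delta(u')$. Apply (b).
\item For an edge $\{g,f(g)\}$, we have $ge_1\in B_{f(g)}$. So $d_\Gamma(g,\lambda f(g))\le\delta(f(g))+O(1)$. Apply (b).
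\item For an edge $\{u,g\}$ with $g=\lambda(u)$, we have $\varepsilon(u)=ge_i$ for some $i$. So $d_T(u,f(g))\le d_T(u,\varepsilon(u))+\max_id_T(ge_i,ge_1)+O(1)$. Apply (a) and (c).
\end{itemize}
The distances in the statement are bounded by sums of these edge lengths over a ball of fixed radius in $\cG$. Since $\cG$ has bounded degree, mass transport completes the proof.
\end{proof}

\subsection{A random covering}

Let $\Theta$ be a finite trivalent tree with $r$ leaves, with a loop attached at each leaf, and fix a vertex $o$ of $\Theta$. Then $\Theta$ is a connected cubic graph with $\pi_1(\Theta,o)\cong\F_r$. Given $T$, choose a uniformly random covering map $\pi:T\to\Theta$. That is, map one vertex uniformly, and extend outward by independent uniform bijections between the half-edges not yet matched. The law of $\pi$ does not depend on the starting vertex. Let $\widetilde X$ be the space of pairs $(x,\pi)$. It carries a free measure-preserving action of $\Gamma$.

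\begin{lem}\label{lem:gap}
The representation of $\Gamma$ on $L^2_0(\widetilde X)$ has no almost invariant vectors.
\end{lem}

\begin{proof}
$\Gamma$ has infinitely many ends, so it is nonamenable. The product structure of $X$ decomposes $L^2_0(X)$ as an orthogonal sum indexed by the nonempty finite subsets of $\Gamma\sqcup V(\cS)$, and $\Gamma$ permutes the summands. The stabilizer of such a subset has a finite-index subgroup that fixes a point of $\Gamma\sqcup V(\cS)$, so it is amenable. Thus $L^2_0(X)$ is a sum of representations induced from amenable subgroups. It is therefore weakly contained in the regular representation, and has no almost invariant vectors.

It remains to treat $\cK=L^2(\widetilde X)\ominus L^2(X)$. This space has a dense set of vectors of the form $\xi=\psi-\E[\psi\mid x]$, where $\psi$ is bounded and depends only on $x$ and on the restriction of $\pi$ to a ball of fixed radius around $f(1)$.

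Given $x$ and the image of a directed edge of $T$, the restrictions of $\pi$ to the two sides of that edge are independent. Along a geodesic of $T$, the images of the directed edges form the stationary non-backtracking walk on $\Theta$. This finite Markov chain is irreducible because $\Theta$ is connected and cubic, and aperiodic because $\Theta$ has a loop. So there is $0<\theta<1$ such that any two vectors $\xi,\xi'$ as above satisfy
$$|\langle\xi,g\xi'\rangle|\le C_{\xi,\xi'}\,\E\,\theta^{d_T(f(1),f(g))}\qquad(g\in\Gamma).$$
Choose $n$ with $2\theta^n<1$. By Jensen's inequality, and because $f$ has bounded fibers,
$$\sum_{g\in\Gamma}\Big(\E\,\theta^{d_T(f(1),f(g))}\Big)^n\le\E\sum_{g\in\Gamma}\theta^{n\,d_T(f(1),f(g))}\lesssim\sum_{i\ge0}2^i\theta^{ni}<\infty .$$
So $\cK^{\otimes n}$ has a total set of vectors with square-summable matrix coefficients, and it embeds in a multiple of the regular representation. Almost invariant vectors in $\cK$ would give almost invariant vectors in $\cK^{\otimes n}$, contradicting nonamenability.
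\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:build}]
Let $Y=\pi^{-1}(o)\subset V(T)$. Path lifting gives a simply transitive action of $\F_r$ on $Y$ that commutes with $\Gamma$. The resulting word metric $d_Y$ is bi-Lipschitz to the restriction of $d_T$, with deterministic constants. Every vertex of $T$ is within distance $\diam\Theta$ of $Y$. Let $f'(g)$ be an equivariantly chosen point of $Y$ nearest to $f(g)$. Then $f'$ has bounded fibers.

Let $\Omega=\{(\omega,y):\omega\in\widetilde X,\ y\in Y_\omega\}$, with counting measure on the fibers. The group $\Gamma$ acts on both coordinates and $\F_r$ acts on the second. The set $\{y=f'(1)\}$ is a fundamental domain for $\F_r$, of measure $1$. The set $\{\lambda(y)=1\}$ is a fundamental domain for $\Gamma$, of measure $\dens(Y)<\infty$. The cocycles satisfy
$$\alpha(g,\omega)f'(1)=f'(g^{-1}),\qquad|\beta(t,(\omega,y))|=d_\Gamma(\lambda(y),\lambda(ty)).$$
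Both are $L^p$ by Lemma \ref{lem:tree}. The embedding $\alpha$ is strict because $f'$ has bounded fibers. This proves the first assertion.

Now suppose that $\beta_1^{(2)}(\Gamma)=r-1$. Gaboriau's proportionality theorem \cite{Gab02} says that $\beta^{(2)}_1(\Gamma)/\beta^{(2)}_1(\F_r)$ is the ratio of the measures of $\Omega/\Gamma$ and $\Omega/\F_r$. So $\dens(Y)=1$.

Take the space of pairs $(\omega,a)$, where $a$ is a vertex of $\cG$, and form its quotient by $\Gamma$. This finite measure space contains $\widetilde X$ and $\Omega/\Gamma$ as subsets of measure $1$. The graph $\cG$ descends to a bounded-degree measure-preserving graph on it. As the action on $\widetilde X$ is free, the components of the quotient graph are copies of $\cG$. By \cite{KST99}, its edges are generated by finitely many measure-preserving Borel involutions. Let $\Delta$ be the group that these generate.

We check the hypotheses of Theorem \ref{thm:GMP}. The maps $f'$ and $\lambda$ have bounded displacement in $\cG$, so each of $\widetilde X$ and $\Omega/\Gamma$ is covered by finitely many $\Delta$-translates of the other. By Lemma \ref{lem:gap}, there is $c>0$ such that the $1$-neighborhood in the Cayley graph of any $U\subset\widetilde X$ has measure at least $\mu(U)+c\mu(U)(1-\mu(U))$. Iterating this bound gives the expansion hypothesis for $A=\widetilde X$.

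The resulting equidecomposition lifts to an equivariant bijection $\phi:\Gamma\to Y$ with bounded displacement in $\cG$. The set $\{y=\phi(1)\}$ is then a fundamental domain for both groups. So $\F_r$ acts on $\widetilde X$ with the same orbits as $\Gamma$. This action is free because $\phi$ is a bijection and the $\Gamma$-action is free. Both actions are ergodic by Lemma \ref{lem:gap}. The two orbit cocycles have word lengths
$$d_Y\big(\phi(1),\phi(g^{-1})\big)\qquad\text{and}\qquad d_\Gamma\big(1,\phi^{-1}(t\phi(1))\big).$$
For fixed $g$ and $t$, the maps $\phi(\gamma)\mapsto\phi(\gamma g^{-1})$ and $\gamma\mapsto\phi^{-1}(t\phi(\gamma))$ have bounded displacement in $\cG$. So both lengths are in $L^p$ by Lemma \ref{lem:tree}.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that $\Gamma$ has an integrable embedding into a finitely generated free group. By Proposition \ref{prop:acc}, $\Gamma$ is accessible. The embedding restricts to an integrable embedding of each one-ended factor, so $\Gamma$ is admissible by Proposition \ref{prop:one}. This applies in particular if $\Gamma$ is IME or IOE to $\F_r$.

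An admissible group with at most two ends is amenable. So an admissible group that is ME to $\F_r$, or that has $\beta_1^{(2)}>0$, has infinitely many ends. If $\Gamma$ is orbit equivalent to $\F_r$, then $\beta_1^{(2)}(\Gamma)=r-1$ by \cite{Gab02}. This proves necessity in all three parts.

Sufficiency in parts 2 and 3 follows from Propositions \ref{prop:hier} and \ref{prop:build} with $p=1$. For part 1, if $\Gamma$ is admissible then $\Gamma*\F_2$ is admissible and has infinitely many ends. The same propositions give a strict integrable embedding of $\Gamma*\F_2$ into $\F_2$, and we restrict it to $\Gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:p}]
Part 1 follows from Lemma \ref{lem:Zd} and Proposition \ref{prop:build}, since $\beta_1^{(2)}(\Z^d*\Z)=1$.

In part 2, $\Gamma$ is accessible by Proposition \ref{prop:acc}. Suppose that it has a one-ended factor $H$. The map $\check f$ is $L$-Lipschitz for some constant $L$, so for $h\in H$,
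$$d_\Gamma(1,h)\le d_\Gamma(1,\check ff(1))+L\,d_G(f(1),f(h))+d_\Gamma(\check ff(h),h).$$
Divide by the word length of $h$ in $H$ and let $h\to\infty$. By \eqref{eq:disp} and Proposition \ref{prop:one}, the right side tends to $0$ in probability. The left side stays bounded away from $0$, because $H$ is undistorted. This contradiction shows that every vertex group of a terminal splitting is finite. So $\Gamma$ is virtually free by \cite{KPS73}.
\end{proof}

\end{document}
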